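\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q_p}
\newcommand{\Z}{\mathbb Z_p}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\vv}{\mathfrak v}
\newcommand{\PP}{\mathbb P}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ad}{\operatorname{ad}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{statement}{Proposition}
\newtheorem{problem}{Problem}
\newtheorem{conclusion}{Conclusion}

\title{Standardness and rigidity of the tail filtrations of $p$-adic unipotent flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A unipotent flow on the quotient $G/\Lambda$ of a semisimple $p$-adic group by a lattice determines a graded graph whose central measures are the invariant measures of the flow. We classify the tail filtrations of these graphs, taken with Haar measure, up to isomorphism. The filtration is standard if $G=\PSL_2(\Q)$. In all other cases it is nonstandard and rigid: every measurable isomorphism is algebraic up to a shift along the orbits, so the filtration determines the group, the lattice and the flow. Noninvertible morphisms are algebraic as well. We also find the $\epsilon$-entropy of Vershik's internal metric up to a bounded term.
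\end{abstract}

\tableofcontents

\section{Introduction}

Our purpose is to solve the isomorphism problem for a large natural class of nonstandard filtrations. In \cite{V14}, Vershik used an iterated Kantorovich metric, the internal metric, to divide the ergodic central measures on graded graphs into standard and nonstandard ones, and asked which graphs are standard. Behind this question stands his older problem of classifying filtrations up to isomorphism \cite{V94}. Standard homogeneous filtrations with a given branching form one isomorphism class. Nonstandard ones have mostly been studied through invariants of entropy type \cite{V94,HHR,VG}, which can show that two filtrations differ but do not describe the isomorphisms.

We consider the filtration formed by the orbits of the growing compact subgroups of a one-parameter unipotent group acting on a $p$-adic homogeneous space $G/\Lambda$. It is the tail filtration of a graded graph in which every vertex has $p$ incoming edges; for $p=2$ it is dyadic. The answer to both questions is a dichotomy. For $G=\PSL_2(\Q)$ the filtration is standard, and so retains no information on the lattice. {\it For every other group it is nonstandard, and every isomorphism between two such filtrations comes from an isomorphism of the groups that matches the lattices and the flows.} For example, the filtration of a product of two $p$-adic horocycle flows determines both lattices, although the filtration of each factor is standard.

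Section~2 contains the definitions and the setting of the problem. In Section~3 we study the internal metric and find its $\epsilon$-entropy (Theorem~1), which decides standardness. Section~4 is devoted to rigidity and ends with the main results, Theorem~2 and Corollary~1. Examples and remaining questions are collected in Section~5.

The closest earlier work concerns Kakutani equivalence of {\it real} unipotent flows. Ratner proved that the horocycle flow is loosely Bernoulli and that its square is not \cite{R78,R79}. Kanigowski, Vinhage and Wei \cite{KVW} computed Ratner's invariant for unipotent flows. Lindenstrauss and Wei \cite{LW} proved that such a flow is either loosely Kronecker or rigid under time changes; see also \cite{NW}. Our theorems are the counterparts of these results for filtrations, and we borrow several ideas. The separation of matched blocks and the estimate of exceptional points in Section~3 are ultrametric versions of arguments from \cite{R79,KVW,LW}. The use of the normalizer follows \cite{LW}, and renormalization and shearing go back to Ratner \cite{R83,R86}.

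The real proof, however, rests on two facts that are unavailable here. The diagonal group is connected, so compatibility with its small elements gives compatibility with all of them; and a time change is asymptotically linear by the ergodic theorem. In the $p$-adic case small elements generate only a compact group, and a time change is an arbitrary automorphism of a tree. The new ingredient is Proposition~2, which compares exact relations in the first group with a ping-pong argument in the second. It shows directly that the renormalizations of an isomorphism form a precompact family. Linearity is derived afterwards.

\section{Basic notions}

\subsection{Unipotent flows, their filtrations and graphs}

Let $\g$ be a semisimple Lie algebra over $\Q$, and let $E\in\g$ be a nilpotent element lying in no proper ideal. We write $e^Y$ for $\exp(\ad Y)$. Let $G\subset\operatorname{Aut}\g$ be the group generated by all $e^Y$ with $Y$ nilpotent. It is an open subgroup of finite index in $\operatorname{Aut}\g$ and a direct product of noncompact simple groups \cite[Ch.~I]{Mar}; a typical example is $\PSL_d(\Q)$. Let $\Lambda\subset G$ be a lattice (it is automatically cocompact), $X=G/\Lambda$, and let $\mu$ be the invariant probability measure on $X$. The stabilizer of $x\in X$ is denoted by $\Lambda_x$. Put
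$$u_t=e^{tE},\quad U=\{u_t:t\in\Q\},\quad B_n=\{t:|t|\le p^n\},\quad U_n=\{u_t:t\in B_n\}.$$
The group $U$ acts freely, because $\Q$ has no nontrivial discrete subgroups. We will use three known results.

\medskip
{\bf A} (\cite{HM}, \cite[Ch.~II]{Mar}). In a unitary representation of $G$, every $U$-fixed vector is $G$-fixed. In particular, $U$ is ergodic on $X$.

\medskip
{\bf B} (\cite[\S2]{KT}). If $f$ is a nonzero vector-valued polynomial on $\Z^k$, then the set $\{\|f\|\le\epsilon\sup\|f\|\}$ has measure at most $C\epsilon^c$, where $c,C>0$ depend only on $k$ and $\deg f$.

\medskip
{\bf C} (Ratner \cite{R95}, Margulis--Tomanov \cite{MT}). An ergodic invariant probability measure of a one-parameter unipotent subgroup on $G/\Lambda$ is concentrated on a single orbit of the closed subgroup of all elements preserving it. We will also apply this to a product of two such spaces.

\medskip
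Let $\xi_n$, $n\ge0$, be the partition of $U_0\backslash X$ into $U_n$-orbits. Its elements consist of $p^n$ points with uniform conditional measures. Thus $\Xi(X)=\{\xi_n\}$ is an ergodic homogeneous filtration, which we call {\it the filtration of the flow}.

To realize it on a graph, choose small compact open subgroups $Q_0\supset Q_1\supset\cdots$ with trivial intersection such that $Q_0\cap U\subset U_0$, the group $U_n$ normalizes $Q_n$, and $U_nQ_n$ is torsion-free and hence acts freely. The vertices of level $n$ are the elements of the finite set $U_nQ_n\backslash X$. The edges between levels $n-1$ and $n$ are the elements of $U_{n-1}Q_n\backslash X$, with the obvious endpoints. Paths from level $0$ to level $n$ correspond bijectively to $U_0Q_n\backslash X$. Hence the path space is $U_0\backslash X$, the tail filtration is $\{\xi_n\}$, and the central measures correspond to the $U$-invariant probability measures on $X$. The ergodic ones are described by~{\bf C}.

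\subsection{The internal metric and standardness}

Given a metric $d$ defining the topology of $X$, put
$$\rho_n(x,y)=\inf_\tau\int_{B_n}d(u_tx,u_{\tau(t)}y)\,dt,$$
where $dt$ is normalized and $\tau$ ranges over the isometries of $B_n$. Then $\rho_0$ is a metric on $U_0\backslash X$. An isometry of $B_n$ permutes the $p$ cosets of $B_{n-1}$ and acts on each of them by an arbitrary isometry. So, by Birkhoff's theorem on bistochastic matrices, $\rho_n$ is obtained from $\rho_{n-1}$ by the Kantorovich construction. This is the internal metric on the path space \cite[Remark~3]{V14}.

The filtration is {\it standard} if it is isomorphic to the tail filtration of a sequence of independent uniform $p$-valued variables. By Vershik's criterion (\cite{V94}, see also \cite[\S2]{VG}), this holds if and only if $\iint\rho_n\,d\mu\,d\mu\to0$. To measure the failure of this condition, let $N_n(\epsilon)$ be the least number of $\rho_n$-balls of radius $\epsilon$ that cover a set of measure at least $1-\epsilon$.

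\subsection{Setting of the classification problem}

Objects related to a second flow over the same field are marked with primes.

\begin{definition}
A measure-preserving map $\psi:X\to X'$ is a morphism if there is a set of full measure such that, whenever $x$ and $u_tx$ belong to it,
$$\psi(u_tx)=u'_{\tau}\psi(x)\quad\text{with }|\tau|=|t|.$$
We write $\tau=\tau_\psi(x,t)$. A morphism is affine if it has the form $g\Lambda\mapsto\theta(g)x'$, where $\theta:G\to G'$ is a continuous surjective homomorphism, $\theta(\Lambda)\subset\Lambda'_{x'}$, and $\theta(u_t)=u'_{\chi t}$ with $|\chi|=1$.
\end{definition}

For almost every $x$, the function $\tau_\psi(x,\cdot)$ extends to an isometry of $\Q$; recall that isometries of $\Q$, or of a ball, are onto and preserve Haar measure. By compactness of balls and freeness, an almost everywhere limit of morphisms is a morphism, and the functions $\tau$ converge almost everywhere too.

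Using Borel sections for the actions of $U_0$ and $U_0'$, we can lift any isomorphism of $\Xi(X)$ with $\Xi(X')$ to a $\Z$-equivariant bijection $X\to X'$. This bijection and its inverse are morphisms.

\begin{problem}
Find which filtrations $\Xi(X)$ are standard and which are isomorphic to each other, and describe the morphisms onto the nonstandard ones.
\end{problem}

\subsection{Local coordinates}

Complete $E$ to an $\mathfrak{sl}_2$-triple $E,H,F$. Let $\s$ be its span and $S\subset G$ the corresponding image of $\SL_2(\Q)$. Decompose $\g$ as an $\s$-module:
$$\g=\s\oplus\vv,\qquad \vv=\bigoplus_{j\ge0}\vv_j,\qquad\text{and put}\quad \kappa=\frac12\sum_j j\dim\vv_j .$$
Here $\vv_j$ is a sum of irreducible modules of highest weight $j$. The components of $v\in\vv$ are denoted by $v_j$, and the largest weight in $\g$ by $D$. We have $\kappa=0$ exactly when $\s$ is an ideal, that is, when $G=\PSL_2(\Q)$. Let $a\in S$ be the image of $\operatorname{diag}(p^{-1},p)$. It multiplies a vector of weight $q$ by $p^{-q}$, and hence its norm by $p^q$. In particular, $aU_na^{-1}=U_{n+2}$.

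Choose a basis of weight vectors adapted to this decomposition and containing $E,H,F$. Multiply the basis by a large power $p^b$, and replace $E,F$ by $p^bE,p^{-b}F$. This only shifts the numbering of the metrics $\rho_n$. When there are two flows we use the same $b$ for both, so the morphisms do not change. Let $\|\cdot\|$ be the maximum norm in the new basis, and also the corresponding operator norm. Thus $\|E\|=1$. Put
$$K_m=\{e^Y:\|Y\|\le p^{-m}\},\qquad K=K_0 .$$
For large $b$, the Campbell--Hausdorff formula gives the following (see \cite{DDMS}).

\medskip
{\bf1.} The $K_m$ are open normal subgroups of the torsion-free compact group $K$, which acts on $\g$ by isometries. The cosets of $K_m$ are the exponentials of the balls of radius $p^{-m}$. Also $\|g-1\|\le p^{-m}$ for $g\in K_m$, and $\|u_t\|\le\max(1,|t|)^D$.

\medskip
{\bf2.} Every $g\in K$ is uniquely written as $g=se^v$ with $s\in S\cap K$, $v\in\vv$, $\|v\|\le1$. The map $\log g\mapsto\log s+v$ is an isometry of the unit ball, and $\log s\in\s$.

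\medskip
{\bf3.} The group $S\cap K$ contains $U_0$ and is identified with a subgroup of $\SL_2(\Z)$. For its element $s=e^{\alpha E+\beta H+\gamma F}$ we have $|s_{12}|=|\alpha|$ and $|s_{21}|=|\gamma|$.

\medskip
The group $K$ acts freely on $X$. If $y=gx$ with $g=se^v\in K$, we call $g$ the {\it displacement} of the pair $(x,y)$ and put $d(x,y)=\|\log g\|$, $v(x,y)=v$. For other pairs put $d(x,y)=1$. From now on we use this metric.

\section{The internal metric and its entropy}

Fix an integer $m\ge D$. The letters $c,C$ denote positive constants, which may change from line to line. They may depend on the flows, on $m$, and on fixed vectors of $\g$, but never on a morphism or a matching.

\subsection{The height of a pair of points}

\begin{definition}
The height $h(x,y)$ is the supremum of the $k\ge0$ such that $d(a^{-i}x,a^{-i}y)\le p^{-m}$ for $0\le i\le k$; if there is no such $k$, it equals $-1$.

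Put $R=p^{m+2}\|F\|$. An element $g\in K$ is an $r$-turn if $g\in s\zeta K_r$, where $\zeta\in K$ acts trivially on $\s$, $s\in S\cap K$, and $|s_{21}|\ge1/R$.
\end{definition}

One should think of $a^{-i}x$ as the ancestors of $x$ in the tree of its orbit. A turn is a displacement at which two lines of ancestors part while staying close to one $S$-orbit. The inverse of an $r$-turn is an $r$-turn.

Since $a^{-1}K_ma\subset K$, induction and the uniqueness in {\bf2} show that if $(x,y)$ has displacement $se^v$ and $h(x,y)\ge k$, then $(a^{-k}x,a^{-k}y)$ has displacement
\begin{equation}\label{disp}
(a^{-k}sa^k)\,e^{a^{-k}v},
\end{equation}
with both factors in $K_m$. For $v\in\vv$ put $\|v\|_k=\max_{t\in B_{2k}}\|u_tv\|$.

\begin{lemma}\label{height}
{\rm(i)} If $t,t'\in B_{2k}$ and both $(x,y)$ and $(u_tx,u_{t'}y)$ have height at least $k$, then $v(u_tx,u_{t'}y)=u_t\,v(x,y)$.

{\rm(ii)} $\|v\|_k\le\max_jp^{jk}\|a^{-k}v_j\|\le C\|v\|_k$.

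{\rm(iii)} Let $0\le h(x,y)=k<\infty$, $v=v(x,y)$, and $r\ge m+D$. If $\|a^{-k}v_j\|\le p^{-r}$ for all $j\ge1$, then the element \eqref{disp} is an $r$-turn.
\end{lemma}

\begin{proof}
Put $w=a^{-k}v$, and in (i) and (iii) write \eqref{disp} as $\bar se^w$.

(i) Let $b=p^{2k}t$, $b'=p^{2k}t'$; these numbers lie in $\Z$. After applying $a^{-k}$, the second pair has displacement $(u_{b'}\bar su_{-b})e^{u_bw}$. By uniqueness, its vector $v$ is $a^ku_bw=u_tv$.

(ii) We have $\|v\|_k=\max_j\max_{b\in\Z}\|a^ku_bw_j\|$, which gives the first inequality. The linear map sending $w_j\in\vv_j$ to the weight $j$ component of the polynomial $b\mapsto u_bw_j$ is injective, which gives the second.

(iii) We have $e^w\in e^{w_0}K_r$, and $e^{w_0}$ acts trivially on $\s$. Further, $a^{-1}e^wa\in K_m$. Since the height is exactly $k$, it follows that $a^{-1}\bar sa\notin K_m$. So the $F$-component of $\log\bar s$ has norm greater than $p^{-m-2}$, and $|\bar s_{21}|\ge1/R$.
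\end{proof}

\subsection{Absence of short cycles}

In this subsection and the next one, $\kappa>0$. Let $\pi:\g\to\vv$ be the projection along $\s$.

\begin{lemma}\label{exc}
There is $\delta>0$ such that the sets
$$\Omega_r=\{x:\ \text{some }\gamma\in\Lambda_x\setminus\{1\}\text{ has }\|\gamma\|\le p^{\delta r}\text{ and }\|\pi(\gamma E)\|\le p^{-r/2}\}$$
satisfy $\mu(\Omega_r)\le Cp^{-cr}$. In particular, for almost every $x$ no nontrivial element of $\Lambda_x$ normalizes $U$.
\end{lemma}

\begin{proof}
The orbit of $E$ under any open subgroup spans an ideal, hence all of $\g$. So $\g$ has a basis of nilpotent elements $E_i$. After multiplying it by a large power of $p$, the polynomial map $g(t)=\prod e^{t_iE_i}$ is a measure-preserving bijection of $\Z^{\dim\g}$ onto an open subgroup $O\subset K$. For $A\in\operatorname{End}\g$ consider the polynomial $f_A(t)=\pi(g(t)Ag(t)^{-1}E)$, whose degree is bounded independently of $A$.

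We claim that $f_A=0$ only for scalar $A$. Take a nonzero highest weight vector $Z\in\vv_j$, $j\ge1$. Since $e^{\sigma Z}$ fixes $E$, the equality $f_A=0$ gives $e^{\sigma Z}AE\in\s$ for all small $\sigma$. Thus $AE\in\s$ and $[Z,AE]\in\s\cap\vv=0$, whence $AE\in\Q E$. The same applies to $g^{-1}Ag$ for $g\in O$, so every $gE$ is an eigenvector of $A$. The eigenvalue is continuous in $g$ and takes finitely many values. It is therefore constant on an open subgroup, and $A$ is scalar.

Hence $\sup\|f_A\|$ is at least $c$ times the distance from $A$ to the scalars. Fix $x_0\in X$. For $\gamma\in\Lambda_{x_0}\setminus\{1\}$ this distance is bounded below. Indeed, if it is less than $1$, then $|\det\gamma|=1$ forces $\|\gamma\|\le1$; there are finitely many such $\gamma$, and none of them is scalar.

At most $CT^C$ elements of $\Lambda_{x_0}$ have norm at most $T$, because two of them satisfy $\|\gamma-\tilde\gamma\|\ge\|1-\gamma^{-1}\tilde\gamma\|/\|\gamma^{-1}\|\ge cT^{-\dim\g}$. By {\bf B},
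$$\mu(\Omega_r\cap Ox_0)\le Cp^{C\delta r}p^{-cr/2}.$$
Take $\delta$ small and cover $X$ by finitely many $O$-orbits. Finally, if $\gamma\in\Lambda_x\setminus\{1\}$ normalizes $U$, then $x\in\Omega_r$ for all large $r$.
\end{proof}

\begin{lemma}\label{cycle}
For every $\ell\ge1$ there is $\delta_\ell\in(0,1)$ with the following property for all large $r$. Let $g_1,\dots,g_\ell$ be $r$-turns, let $|t_i|\le p^{\delta_\ell r}$ for $0\le i\le\ell$, and let $|t_i|>R$ for $0<i<\ell$. Then
$$\gamma=u_{t_\ell}g_\ell u_{t_{\ell-1}}\cdots u_{t_1}g_1u_{t_0}$$
fixes no point outside $\Omega_r$.
\end{lemma}

\begin{proof}
Let $\bar s\in S$ be the same word with each $g_i\in s_i\zeta_iK_r$ replaced by $s_i$, and put $T=p^{(\ell+1)D\delta_\ell r}$. Then $\|\gamma\|\le T$. Since the $\zeta_i$ act trivially on $\s$, we also have $\|\gamma E-\bar sE\|\le Tp^{-r}$. For small $\delta_\ell$ this gives both inequalities in the definition of $\Omega_r$. It remains to check that $\gamma\ne1$.

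Apply the factors of $\bar s$ successively to the column $(1,0)$. After $s_1$ we have a column $(\alpha,\beta)$ with $|\beta|\ge1/R$ and $|\alpha|\le R|\beta|$. For $0<i<\ell$, the matrix $s_{i+1}u_{t_i}$ sends such a column to one whose second entry has modulus $|(s_{i+1})_{21}t_i\beta|>|\beta|$ and whose first entry has modulus at most $|t_i\beta|$. So both inequalities persist, and $|\bar s_{21}|\ge1/R$. The coefficient of $F$ in $\bar sE$ is $-\bar s_{21}^{\,2}$. Hence $\gamma E\ne E$ for large $r$.
\end{proof}

\subsection{Matchings}

\begin{definition}
An $n$-matching is a random pair $(x,y)=(u_tx_0,u_{\tau(t)}y_0)$, where $x_0,y_0\in X$ and the isometry $\tau$ of $B_{2n}$ are random, $t$ is uniform in $B_{2n}$ and independent of them, and $x$ has distribution $\mu$.
\end{definition}

The next proposition says that matched points are rarely close unless their ancestors are close almost up to the top level.

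\begin{statement}\label{match}
Let $(x,y)$ be an $n$-matching, $h=h(x,y)$, $v=v(x,y)$. For $0\le k\le n$ and integers $L\ge0$,
\begin{gather}
\PP\bigl(h\ge k,\ \|v\|_k>p^L\|v\|\bigr)\le Cp^{-cL},\label{ma}\\
\PP(h=k)\le Cp^{-c\min(k,n-k)},\label{mb}\\
\PP(h<n-L)\le\PP\bigl(d(x,y)>p^{-m-DL}\bigr)+Cp^{-cL}.\label{mc}
\end{gather}
\end{statement}

\begin{proof}
Fix $x_0,y_0,\tau$ and a coset of $B_{2k}$. Suppose it contains a parameter $t_0$ with $h\ge k$, and let $v^0$ be the corresponding vector. By Lemma~\ref{height}(i), every parameter $t$ in this coset with $h\ge k$ has $v=u_{t-t_0}v^0$, and so $\|v\|_k=\|v^0\|_k$. Now \eqref{ma} follows from {\bf B}.

For \eqref{mb} we may assume that $k$ is large. Put $r=\lfloor k/3\rfloor$. Call a parameter $t$ terminal if $h=k$, $\|v\|_k\le p^{k/2}$ and $a^{-k}x\notin\Omega_r$. By \eqref{ma} and Lemma~\ref{exc}, the nonterminal parameters with $h=k$ have probability at most $Cp^{-ck}$. For a terminal parameter, \eqref{disp} is an $r$-turn by Lemma~\ref{height}(ii),(iii).

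Let $t,\tilde t$ be terminal for the same $x_0,y_0,\tau$, with turns $g,\tilde g$. Put $T=p^{2k}(\tilde t-t)$ and $T'=p^{2k}(\tau(\tilde t)-\tau(t))$, so that $|T|=|T'|$. The element $u_{-T}\tilde g^{-1}u_{T'}g$ fixes $a^{-k}u_tx_0$. By Lemma~\ref{cycle} we cannot have $R<|T|\le p^{\delta_2r}$. Put $i=\min(\lfloor\delta_2r\rfloor,2n-2k)$. In every coset of $B_{2k+i}$ the terminal parameters therefore lie in one ball of relative measure at most $Rp^{-i}$. This proves \eqref{mb}.

Finally, $d(x,y)\le p^{-m-DL}$ implies $h\ge L$. Summing \eqref{mb} over $L\le k<n-L$ gives \eqref{mc}.
\end{proof}

\subsection{The entropy of the internal metric}

\begin{theorem}
For every sufficiently small $\epsilon>0$,
$$\log N_n(\epsilon)=\kappa n\log p+O_\epsilon(1).$$
The filtration $\Xi(X)$ is standard if and only if $G=\PSL_2(\Q)$.
\end{theorem}

\begin{proof}
Any two initial metrics satisfy $\tilde d\le\eta+C_\eta d$ for every $\eta>0$, and this inequality passes to $\rho_n$. So the statement does not depend on the initial metric. The shift $b$ in Section~2.4 can have either parity, so it suffices to estimate $N_{2n}$.

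{\it Upper bound.} Let $i\ge1$ and $a^{-n}y=se^wa^{-n}x$, where $s\in S\cap K_i$, $w\in\vv$ and $\|w_j\|\le p^{-i-jn}$ for all $j$. The map
$$t\mapsto t'=\frac{s_{11}t-s_{12}}{s_{22}-s_{21}t}$$
is an isometry of $\Z$ with $|t'-t|\le p^{-i}$. The element $u_{t'}su_{-t}\in S\cap K_i$ is lower triangular, so its conjugate by $a^n$ stays in $K_i$. Also $\|a^nu_tw\|\le p^{-i}$. Since
$$u_{p^{-2n}t'}\,y=a^n(u_{t'}su_{-t})a^{-n}\;e^{a^nu_tw}\;u_{p^{-2n}t}\,x,$$
we get $\rho_{2n}(x,y)\le p^{-i}$. Hence every $\rho_{2n}$-ball of radius $\epsilon$ has measure at least $c_\epsilon p^{-2\kappa n}$. A maximal separated set now gives the upper bound.

{\it Lower bound.} Let $\kappa>0$, and take a cover with $N=N_{2n}(\epsilon)$ centers. Let $x_0$ have distribution $\mu$, let $y_0$ be the nearest center, and choose a nearly optimal $\tau$ from a countable dense set of isometries. We obtain an $n$-matching in which the mean of $d(x,y)$ is at most $3\epsilon$. Take $L$ large and then $\epsilon$ small. By \eqref{ma} and \eqref{mc}, with probability at least $1/2$ we have $h\ge k=n-L$ and $\|v\|_k\le p^L$. In that case, by Lemma~\ref{height}(ii),
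$$a^{-k}x\in e^{-w}(S\cap K)\,U_{2L}\,a^{-k}y_0,\qquad \|w_j\|\le\min(1,Cp^{L-jk}).$$
The group $U_{2L}$ consists of $p^{2L}$ cosets of $U_0\subset S\cap K$. So for each center these points fill a set of measure at most $C_Lp^{-2\kappa n}$. Thus $1/2\le NC_Lp^{-2\kappa n}$.

{\it Standardness.} Put $I_n=\iint\rho_n\,d\mu\,d\mu$. If $I_n\to0$, then $N_n(\epsilon)=1$ for large $n$, so $\kappa=0$. Conversely, let $\kappa=0$. Using product couplings in the Kantorovich construction, we see that for $n>k$ the function $\rho_n$ is at most the average of $\rho_k$ over $U_n\times U_n$. Hence $I_n$ decreases to a limit $I$. By ergodicity these averages tend to the constant $I_k$ in $L^1$ as $n\to\infty$. By the upper bound, $\rho_{2n}\le\epsilon$ on a subset of $X\times X$ of measure $c_\epsilon>0$ independent of $n$. Therefore $I\le c_\epsilon\epsilon+(1-c_\epsilon)I_k$. Letting $k\to\infty$, we get $I\le\epsilon$ for every $\epsilon$.
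\end{proof}

\section{Renormalization and rigidity}

Throughout this section $\kappa'>0$. Heights, turns and the sets $\Omega_r$ refer to $X'$, and $m\ge D'$. We omit the primes on $a$ and $d$.

If $\psi$ is a morphism, then so are its {\it renormalizations} $\psi_n=a^{-n}\psi a^n$ and the maps $\psi\circ g$ with $g$ centralizing $U$. Let $\psi,\tilde\psi$ be morphisms, let $(x_0,y_0)$ be a random pair with both marginals $\mu$, and let $t$ be independent and uniform in $B_{2n}$. Then $(\psi(u_tx_0),\tilde\psi(u_ty_0))$ is an $n$-matching in $X'$: take $\tau_\psi(x_0,t)$ as the new parameter.

\subsection{Turns are rare}

We first produce many exact relations in $G$. For a nilpotent $Y\in\g$ consider the matrix-valued polynomial
$$\Psi_\ell(\varepsilon,\lambda,b)=(u_{-b_\ell}e^{\varepsilon\lambda_\ell Y}u_{b_\ell})\cdots(u_{-b_1}e^{\varepsilon\lambda_1Y}u_{b_1}).$$

\begin{lemma}\label{rel}
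There are an even $\ell$ and a nonzero polynomial $P(\lambda,b)$ with the following property. For all $\varepsilon\in\Z$ and $\lambda\in\Z^\ell$ there is an isometric action $b\mapsto b(\sigma)$ of the group $\Z$ on $\Z^\ell$ that preserves $\Psi_\ell(\varepsilon,\lambda,\cdot)$ and satisfies
$$|b_\ell(\sigma)-b_\ell-\sigma P(\lambda,b)|\le|\sigma|^2 .$$
\end{lemma}

\begin{proof}
The matrix $A_i=\Psi_\ell^{-1}\,\partial\Psi_\ell/\partial b_i$ has polynomial entries and does not depend on $\ell\ge i$. Let $\mathbb K$ be the field of rational functions in all the variables $\lambda_i,b_i$, $i\ge1$. The ring $\mathbb K[\varepsilon]$ is Noetherian. So for all large $\ell$, in particular for an even one, $A_\ell$ is a $\mathbb K[\varepsilon]$-linear combination of $A_1,\dots,A_{\ell-1}$.

Clear the denominators, and give the variables with indices greater than $\ell$ generic values. We obtain a vector field $\partial=\sum_{i\le\ell}P_i\,\partial/\partial b_i$ with $\partial\Psi_\ell=0$, where the $P_i$ are polynomials in $\varepsilon,\lambda,b$, and $P=P_\ell$ is nonzero and independent of $\varepsilon$. Scale it so that all coefficients lie in $p^2\Z$.

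The numbers $p^{2k}/k!$ lie in $\Z$ and tend to zero. Hence the series $b(\sigma)=\exp(\sigma\partial)b$ converges for $\sigma\in\Z$ and has integral coefficients. It defines an action of $\Z$ by $1$-Lipschitz maps, which are then isometries. This action has the required properties.
\end{proof}

The following estimate is the main step of the paper. It is essential that it is uniform over all morphisms.

\begin{statement}\label{turns}
Let $Y\in\g$ be a vector of weight $-q<0$. For every morphism $\psi$, every $r\ge1$, and every $\varepsilon$ with $|\varepsilon|\le p^{-qr}$, the set
$$\mathcal E=\{(z,\lambda)\in X\times\Z:\ \psi(e^{\varepsilon\lambda Y}z)=g\psi(z)\text{ for some $r$-turn }g\}$$
has measure at most $Cp^{-cr}$.
\end{statement}

\begin{proof}
Let $\eta$ be this measure. Take $\ell$ and $P$ from Lemma~\ref{rel}. We may assume that $r$ is large. Put $J=\lfloor\delta_{2\ell}r/2\rfloor$ and $\bar u_b=a^Ju_ba^{-J}$.

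For $\lambda,b\in\Z$ consider the step $z\mapsto\bar u_{-b}e^{\varepsilon\lambda Y}\bar u_bz$, and call it turning if $(\bar u_bz,\lambda)\in\mathcal E$. A triple $(z,\lambda,b)\in X\times\Z^\ell\times\Z^\ell$ defines a path of $\ell$ steps from $z$ to
$$z^*=a^J\Psi_\ell(p^{-qJ}\varepsilon,\lambda,b)a^{-J}z .$$
Note that $p^{-qJ}\varepsilon\in\Z$. Let $\mathcal P$ be the set of triples all of whose steps are turning. Its measure is $\langle \mathcal A^\ell1,1\rangle$, where
$$(\mathcal Af)(z)=\iint 1_{\mathcal E}(\bar u_bz,\lambda)\,f(\bar u_{-b}e^{\varepsilon\lambda Y}\bar u_bz)\,d\lambda\,db .$$
The involution $(z,\lambda)\mapsto(e^{\varepsilon\lambda Y}z,-\lambda)$ preserves $\mathcal E$, so $\mathcal A$ is self-adjoint. As $\ell$ is even, the spectral theorem and Jensen's inequality show that $\mathcal P$ has measure at least $\langle \mathcal A1,1\rangle^\ell=\eta^\ell$. (This is the easy case of the Blakley--Roy inequality \cite{BR}.)

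Remove from $\mathcal P$ the triples for which
$$\psi(z)\in\Omega_r,\quad\text{or}\quad|P(\lambda,b)|\le p^{-J/2},\quad\text{or}\quad|b_{i+1}-b_i|\le p^{-J}\text{ for some }i .$$
By Lemma~\ref{exc} and {\bf B}, they have measure at most $Cp^{-cr}$. Remove also the null set of triples for which some point of the path, intermediate points included, lies outside the set in Definition~1. Denote what remains by $\mathcal P_0$.

Suppose that $(z,\lambda,b)$ and $(z,\lambda,b(\sigma))$ both lie in $\mathcal P_0$, with $p^{-J}<|\sigma|\le p^{-J/2}$. The two paths have the same endpoint $z^*$, and $|b_\ell(\sigma)-b_\ell|=|\sigma P(\lambda,b)|>p^{-3J/2}$. Applying $\psi$ to the first path, we get
$$\psi(z^*)=u'_{T_\ell}g_\ell u'_{T_{\ell-1}}\cdots g_1u'_{T_0}\psi(z).$$
Here the $g_i$ are $r$-turns, all $|T_i|\le p^{2J}$, and $|T_i|=p^{2J}|b_{i+1}-b_i|>p^J$ for $0<i<\ell$. The second path gives a similar word with $\tilde g_i,\tilde T_i$. Since $\psi$ is isometric on the orbit of $z^*$,
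$$|T_\ell-\tilde T_\ell|=p^{2J}|b_\ell(\sigma)-b_\ell|>p^{J/2}.$$
Thus the word
$$u'_{-\tilde T_0}\tilde g_1^{-1}u'_{-\tilde T_1}\cdots\tilde g_\ell^{-1}\,u'_{T_\ell-\tilde T_\ell}\,g_\ell\cdots u'_{T_1}g_1u'_{T_0}$$
fixes the point $\psi(z)\notin\Omega_r$. This contradicts Lemma~\ref{cycle}.

Consequently, along every orbit of the measure-preserving action of the group $\{|\sigma|\le p^{-J/2}\}$, the visits to $\mathcal P_0$ lie in a single coset of $\{|\sigma|\le p^{-J}\}$. So $\mathcal P_0$ has measure at most $Cp^{-J/2}$. Altogether $\eta^\ell\le Cp^{-cr}$.
\end{proof}

\subsection{Compactness of the renormalizations}

From now on we fix a morphism $\varphi$. Like any measurable map, it satisfies $\varphi(gx)\to\varphi(x)$ in measure as $g\to1$.

Let $Y\in\g$ be a lowest weight vector of weight $-q<0$. Given integers $A,k,M$, put $n=\lfloor(M+k-A)/2\rfloor$. Take independent uniform $x_0\in X$, $\lambda\in\Z$, $t\in B_{2n}$, and consider the $n$-matching
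\begin{equation}\label{pair}
x=\varphi(u_tx_0),\qquad y=\varphi\bigl(u_t\exp(p^{q(M+k)}\lambda Y)\,x_0\bigr).
\end{equation}
The polynomial $u_tY$ has degree $q$. Hence the second argument of $\varphi$ is obtained from the first by applying
\begin{equation}\label{shear}
\exp(\sigma Z+Y_0),\qquad Z=(\ad E)^qY,\quad|\sigma|\le Cp^{-A},\quad\|Y_0\|\le Cp^{-2n},
\end{equation}
where $\sigma$ and $Y_0$ depend only on $\lambda$ and $t$.

\begin{lemma}\label{stable}
Let $\eta>0$. If $A$, then $k$, and then $M$ are chosen large enough, then with probability at least $1-\eta$ the pair \eqref{pair} satisfies $h\ge M$ and $\|a^{-M}v\|\le\|v\|$.
\end{lemma}

\begin{proof}
Take $L$ large and then $A$ large, and put $n_1=n-L$. By \eqref{shear}, \eqref{ma} and \eqref{mc}, for large $M$ we have $h\ge n_1$ and $\|v\|_{n_1}\le p^L\|v\|$ with probability at least $1-\eta/2$. We work on this event. For large $M$ we also have $n_1<M$.

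Let $n_1\le l\le M$ and $j\ge1$. Note that $2n_1\ge M+k-A-2L-1$. If $k$ is large compared with $A$ and $L$, then Lemma~\ref{height}(ii) gives
$$\|a^{-l}v_j\|\le p^{j(l-n_1)}\|a^{-n_1}v_j\|\le Cp^{L-j(2n_1-l)}\|v\|\le p^{-r(l)}\|v\|,$$
where $r(l)=M-l+\lfloor k/2\rfloor$. Since $a$ fixes $v_0$, we obtain $\|a^{-M}v\|\le\|v\|$.

If $h=l<M$, then by Lemma~\ref{height}(iii) the displacement of $(a^{-l}x,a^{-l}y)$ is an $r(l)$-turn. For fixed $t$ this pair equals $(\psi(z),\psi(e^{\varepsilon\lambda Y}z))$ with
$$\psi=(\varphi\circ u_t)_l,\qquad z=a^{-l}x_0,\qquad\varepsilon=p^{q(M+k-l)} .$$
By Proposition~\ref{turns}, this happens with probability at most $Cp^{-cr(l)}$. The sum over $l$ is at most $Cp^{-ck}$, which is less than $\eta/2$ for large $k$.
\end{proof}

Put $z=a^{-M}x_0$ and $w=\exp(p^{qk}\lambda Y)$. Then
\begin{equation}\label{top}
a^{-M}x\in U'_{2n-2M}\,\varphi_M(z),\qquad a^{-M}y\in U'_{2n-2M}\,\varphi_M(wz),
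\end{equation}
and the group $U'_{2n-2M}$ shrinks to the identity as $M\to\infty$. Thus the lemma gives equicontinuity of the maps $\varphi_M$ in the direction $Y$.

Let $\mathcal Y$ consist of $E$ and a basis of lowest weight vectors of negative weights in $\g$. Call a measurable function $\omega:G\to[0,1]$ a {\it length} if $\omega(g^{-1})=\omega(g)$ and $\omega(g\tilde g)\le\omega(g)+\omega(\tilde g)$.

\begin{lemma}\label{gen}
There is a constant $C_0$ with the following property. For each $Y\in\mathcal Y$ choose a group $W_Y=\exp(p^{k_Y}\Z Y)$. Then there is $i$ such that every length whose mean on each $W_Y$ is at most $\eta$ is at most $C_0\eta$ on $K_i$.
\end{lemma}

\begin{proof}
The subalgebra generated by $\mathcal Y$ is the one generated by $[\s,\g]$. It is normalized by $\vv_0$, so it is an ideal; as it contains $E$, it equals $\g$. By \cite[Proposition~2.2]{Bor}, some fixed map $(\sigma_1,\dots,\sigma_b)\mapsto\prod e^{\sigma_iY_i}$ with $Y_i\in\mathcal Y$ is dominant onto the identity component of $\operatorname{Aut}\g$. It is a submersion on a nonempty Zariski open set, and this set meets every $p$-adic neighborhood of zero. So $V=W_{Y_1}\cdots W_{Y_b}$ has interior points, and $VV^{-1}$ contains some $K_i$. Every element of $W_Y$ is a product of two uniformly distributed ones, so its length is at most $2\eta$. Take $C_0=4b$.
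\end{proof}

\begin{statement}\label{compact}
The lengths $\omega_M(g)=\int d(\varphi_M(gz),\varphi_M(z))\,d\mu(z)$ satisfy
$$\lim_{i\to\infty}\ \limsup_{M\to\infty}\ \sup_{g\in K_i}\omega_M(g)=0 .$$
A subsequence of $\{\varphi_M\}$ converges almost everywhere to a morphism $\Phi$.
\end{statement}

\begin{proof}
We have $\omega_M(u_t)\le|t|$. For the other $Y\in\mathcal Y$, Lemma~\ref{stable} and \eqref{top} give a group $W_Y$ on which the mean of $\omega_M$ is at most $\eta+p^{-m}$ for all large $M$. As $\eta$ and $m$ are arbitrary, Lemma~\ref{gen} gives the first assertion.

By Fubini's theorem, $\varphi_M$ is within $L^1$-distance $\sup_{K_i}\omega_M$ of a map that is constant on each of the finitely many $K_i$-orbits. Such maps form a compact set. Hence $\{\varphi_M\}$ is totally bounded in $L^1$.
\end{proof}

\subsection{Close morphisms and the centralizer}

From here on we may take $m=D'$.

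\begin{statement}\label{close}
Let $\psi,\tilde\psi$ be morphisms. As $\int d(\psi,\tilde\psi)\,d\mu\to0$, the measure of the set $\{x:h(\psi(x),\tilde\psi(x))=\infty\}$ tends to $1$. If this measure is positive, then there is an element $\nu=e^{\beta H'}e^v\in K'$, with $v\in\vv'$ and $[E',v]=0$, such that
$$\tilde\psi(x)\in U'\nu\,\psi(x)\quad\text{for almost all }x\in X.$$
Almost everywhere on the above set, the displacement lies in $U'_0\nu$.
\end{statement}

\begin{proof}
The pair $(\psi(x),\tilde\psi(x))$ is distributed as an $n$-matching for every $n$. So the first assertion follows from \eqref{mc}.

Let $h=\infty$, and let $se^v$ be the displacement. By \eqref{disp}, $s$ is upper triangular. Letting $k\to\infty$ and then $L\to\infty$ in \eqref{ma}, we see that almost surely the polynomial $u'_tv$ is bounded on $\Q$. So it is constant, and $[E',v]=0$. Thus the displacement lies in $U_0'e^{\beta H'}e^v$ for some $\beta$, and it normalizes $U'$.

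The set of $x$ such that $\tilde\psi(x)=\nu(x)\psi(x)$ for some $\nu(x)$ normalizing $U'$ is $U$-invariant mod $0$, and therefore has full measure. By Lemma~\ref{exc}, $\nu(x)$ is almost surely unique. The coset $U'\nu(x)$ is a $U$-invariant measurable function, hence a constant.
\end{proof}

\begin{lemma}\label{cent}
For every highest weight vector $Z\in\g$ of positive weight there is $Z'\in\vv'$ such that
\begin{equation}\label{Zprime}
v\bigl(\varphi(x),\varphi(e^{\sigma Z}x)\bigr)=\sigma Z'
\end{equation}
outside a set of $x$ whose measure tends to zero with $\sigma$. For at least one such $Z$ we have $Z'\ne0$.
\end{lemma}

\begin{proof}
For small $\sigma$ apply Proposition~\ref{close} to $\varphi$ and $\varphi\circ e^{\sigma Z}$. We get elements $\nu(\sigma)=e^{\beta(\sigma)H'}e^{v(\sigma)}$, which tend to $1$ as $\sigma\to0$. On the set where the height is infinite, \eqref{disp} gives
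$$\liminf_{M\to\infty}d\bigl(a^{-M}\varphi(x),a^{-M}\varphi(e^{\sigma Z}x)\bigr)\ge\|\beta(\sigma)H'\| .$$
The mean of this distance is $\omega_M(a^{-M}e^{\sigma Z}a^M)$, which tends to zero by Proposition~\ref{compact}. So $\beta(\sigma)=0$.

By the uniqueness of $\nu(x)$, the map $\sigma\mapsto U'\nu(\sigma)$ is a continuous homomorphism from a small ball into the quotient of the centralizer of $U'$ by $U'$. The Lie algebra of this $p$-adic Lie group is identified with $\vv'\cap\ker\ad E'$. Near zero the homomorphism is therefore $\sigma\mapsto U'e^{\sigma Z'}$ with $Z'$ in this space. This proves \eqref{Zprime}.

We record a consequence of the continuity of $v$ and the continuity of $\varphi$ in measure:

\smallskip
$(*)$ replacing $e^{\sigma Z}$ by $e^{\sigma Z+Y_0}$ changes the left side of \eqref{Zprime} by a quantity that tends to zero in measure as $Y_0\to0$, uniformly in small $\sigma$.
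\smallskip

Now suppose that $Z'=0$ for every $Z$. Consider the length
$$\omega(g)=\mu\{z:\Phi(gz)\notin(S'\cap K')\Phi(z)\}.$$
It vanishes on $U_0$. Take $Y\in\mathcal Y\setminus\{E\}$, $\eta>0$, and the matching \eqref{pair} with $A$ and $k$ large. By \eqref{shear} and $(*)$, outside an event of probability $\eta$ the vector $v(x,y)$ tends to zero in probability as $M\to\infty$. By Lemma~\ref{stable}, outside a further event of probability $\eta$ we have $h\ge M$ and $\|a^{-M}v\|\le\|v\|$. Passing to the limit in \eqref{disp} and \eqref{top}, we see that the mean of $\omega$ on $\exp(p^{qk}\Z Y)$ is at most $2\eta$.

For small $\eta$, Lemma~\ref{gen} gives $\omega\le1/2$ on some $K_i$. By Fubini's theorem, $\Phi$ then maps a set of positive measure into a single orbit of $S'\cap K'$. This orbit has measure zero, because $\dim G'>3$. But $\Phi$ preserves measure, a contradiction.
\end{proof}

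\subsection{Linearity of the limit}

\begin{statement}\label{linear}
There is $\chi$ with $|\chi|=1$ such that $\Phi(u_tz)=u'_{\chi t}\Phi(z)$ for every $t$ and almost all $z$.
\end{statement}

\begin{proof}
Take $Z$ with $Z'\ne0$, and $Y$ with $[E,Y]=Z$. Fix $L$, put $\varepsilon=p^{2n+3L}$, and consider the $(n+L)$-matching
$$\bigl(\varphi(u_tx_0),\ \varphi(u_te^{\varepsilon Y}x_0)\bigr),\qquad t\in B_{2n+2L}.$$
Here $u_te^{\varepsilon Y}u_{-t}=\exp(\varepsilon tZ+\varepsilon Y)$ and $|\varepsilon t|\le p^{-L}$. By \eqref{mc} and $(*)$, outside an event of probability $\eta_L+o(1)$ we have
\begin{equation}\label{lin}
h\ge n,\qquad v=\varepsilon tZ'+o(1).
\end{equation}
Here $o(1)$ refers to $n\to\infty$, and $\eta_L\to0$ as $L\to\infty$.

Take independent uniform $t_*\in B_{2n+2L}$ and $\sigma_0,\dots,\sigma_{D'+1}\in\Z$. Each $t_i=t_*+p^{-2n}\sigma_i$ is uniform in $B_{2n+2L}$. Put $z=a^{-n}u_{t_*}x_0$ and $\tau_i=\tau_{\varphi_n}(z,\sigma_i)$. Suppose that \eqref{lin} holds at all the $t_i$, with vectors $v^i$. By Lemma~\ref{height}(i),
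$$v^i=u'_{p^{-2n}(\tau_i-\tau_0)}\,v^0 .$$
Thus the $v^i$ are the values at the points $\tau_i$ of one polynomial of degree at most $D'$, and their divided difference of order $D'+1$ vanishes. On the other hand, $v^i=\varepsilon t_*Z'+p^{3L}\sigma_iZ'+o(1)$, and the numbers $|\tau_i-\tau_j|=|\sigma_i-\sigma_j|$ do not depend on $n$. Hence
$$\Delta_n=\sum_i\frac{\sigma_i}{\prod_{j\ne i}(\tau_i-\tau_j)}$$
tends to zero in probability outside an event of probability $(D'+2)\eta_L$. The point $z$ is uniform and independent of the $\sigma_i$, so the distribution of $\Delta_n$ does not involve $L$. Therefore $\Delta_n\to0$ in probability.

For each $b$, the renormalization $\Phi_b$ is the limit of $\varphi_{M+b}$ along our subsequence. So the corresponding divided difference for $\Phi_b$ vanishes almost surely. This means that, for almost every $z$, the inverse of the isometry $\tau_{\Phi_b}(z,\cdot)$ is a polynomial on $\Z$. Since
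$$\tau_{\Phi_b}(z,\sigma)=p^{2b}\tau_\Phi(a^bz,p^{-2b}\sigma),$$
the inverse of $\tau_\Phi(z,\cdot)$ is a polynomial on every ball, and hence on $\Q$. A polynomial isometry of $\Q$ has degree one, so $\tau_\Phi(z,t)=\chi(z)t$. The cocycle identity for $\tau_\Phi$ shows that $\chi$ is $U$-invariant, hence constant.
\end{proof}

\subsection{The classification theorem}

\begin{theorem}
Let $G'\ne\PSL_2(\Q)$. For every morphism $\varphi:X\to X'$ there is an affine morphism $\alpha$ such that $\varphi(x)\in U'\alpha(x)$ for almost all $x$.
\end{theorem}

\begin{proof}
By Proposition~\ref{linear}, the measure on the graph of $\Phi$ is invariant and ergodic under the unipotent flow $(u_t,u'_{\chi t})$ on $X\times X'$. Let $\mathcal L\subset G\times G'$ be its stabilizer. By {\bf C}, the measure is concentrated on one $\mathcal L$-orbit.

The projection $O$ of $\mathcal L$ to $G$ has an orbit of full measure in $X$. So $O$ has positive Haar measure and is open. It contains $U$, and {\bf A} applied to $\ell^2(G/O)$ gives $O=G$. In the same way $\mathcal L$ projects onto $G'$. If $(1,g')\in\mathcal L$, then $g'$ acts trivially on $X'$. Hence $g'=1$, since $G'$ has no nontrivial discrete normal subgroups. So $\mathcal L$ is the graph of a continuous surjective homomorphism $\theta$, with $\theta(u_t)=u'_{\chi t}$ and $\Phi(gx)=\theta(g)\Phi(x)$. Thus $\Phi$ is affine.

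For a large $M$ in our subsequence, Proposition~\ref{close} gives $\varphi_M(z)\in U'\nu\Phi(z)$ almost everywhere, with $\nu\in K'$ normalizing $U'$. Take $\alpha(x)=a^M\nu\,\Phi(a^{-M}x)$.
\end{proof}

\begin{corollary}
The filtrations $\Xi(X)$ and $\Xi(X')$ are isomorphic if and only if one of the following holds.

{\rm1.} Both $G$ and $G'$ are $\PSL_2(\Q)$.

{\rm2.} There is an isomorphism $\theta:G\to G'$ such that $\theta(\Lambda)$ is conjugate to $\Lambda'$ and $\theta(u_t)=u'_{\chi t}$ with $|\chi|=1$.

\noindent Outside case {\rm1}, every isomorphism is the composition of an affine one with an automorphism that preserves almost every tail class.
\end{corollary}

\begin{proof}
By Theorem~1, only the case $\kappa,\kappa'>0$ needs discussion, and condition~2 is clearly sufficient. Lift an isomorphism to an invertible morphism $\varphi$, and take $\alpha(g\Lambda)=\theta(g)x'$ from Theorem~2.

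Let $x,\tilde x$ be uniform points that are conditionally independent given $\alpha(x)=\alpha(\tilde x)$. Then $\varphi(\tilde x)\in U'\varphi(x)$, so $\tilde x\in Ux$. Since $\alpha$ is injective on $U$-orbits, $\tilde x=x$ almost surely. The fibers of $\alpha$ are copies of $\theta^{-1}(\Lambda'_{x'})/\Lambda$ with its invariant measure, so they are points. Hence $\theta(\Lambda)=\Lambda'_{x'}$, and the kernel of $\theta$ is discrete and therefore trivial.
\end{proof}

\begin{conclusion}
For the graphs of $p$-adic unipotent flows with Haar measure there are exactly two possibilities. Either the internal metric has bounded $\epsilon$-entropy and the tail filtration is standard; or the $\epsilon$-entropy grows linearly and the tail filtration, as an abstract measure-theoretic object, determines the group, the lattice and the flow.
\end{conclusion}

\section{Comments and examples}

\subsection{Examples}

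Let $G=\PSL_2(\Q)^2$ and $\Lambda=\Lambda_1\times\Lambda_2$, and let $U$ act diagonally. The two coordinate projections are morphisms onto standard filtrations, whereas $\kappa=3$. By Corollary~1, $\Xi(X)$ determines the unordered pair of the $\operatorname{PGL}_2(\Q)$-conjugacy classes of $\Lambda_1$ and $\Lambda_2$. Torsion-free lattices here are Schottky groups, which form continuous families \cite{Lub}, and the filtration determines the two Mumford curves that they uniformize. For $p=2$ we obtain a continuum of pairwise nonisomorphic dyadic filtrations whose $\epsilon$-entropies all equal $3n\log2+O_\epsilon(1)$.

Let $G=\PSL_d(\Q)$, $d\ge3$, and let $E$ be an elementary matrix. Then $\kappa=2d-4$, so the filtration is nonstandard for every lattice. In both examples the ergodic central measures have the algebraic description {\bf C}. Thus these are natural graphs whose central measures can be described, although not by the compactness method of \cite{V14}.

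All our filtrations are stationary: $\{\xi_{2n}\}$ is the filtration of pasts of the endomorphism of $U_0\backslash X$ induced by $a^{-1}$. Their $\epsilon$-entropy is only logarithmic in the size $p^n$ of a class. For a constructed nonstandard example based on a zero entropy system, see \cite{Hof}.

\subsection{Remaining questions}

We have answered Vershik's question on standardness only for the class considered here. Unipotent groups of higher dimension, for which the filtration also depends on the shape of the compact subgroups, are not treated. Neither are flows that are trivial in some simple factor, or fields of positive characteristic.

By the lacunary isomorphism theorem \cite{V94}, every $\Xi(X)$ becomes standard after a sufficiently strong rarefaction. The proofs above suggest that the transition occurs for geometric progressions, but we have not proved this.

\begin{problem}
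For which sequences $n_k$ is the filtration $\{\xi_{n_k}\}$ standard, and for which does it still determine the lattice?
\end{problem}

\end{document}
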